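# On the Memory Required to Decode a Stream of Noisy Parities

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies a destination with $m$ bits of memory that must recover $n$ source bits from a stream of random binary combinations, each received correctly with probability $(1+\varepsilon)/2$. This is the problem of learning parity with noise. Storing $O(n/\varepsilon^2)$ packets, that is, $O(n^2/\varepsilon^2)$ bits, is enough. Garg, Kothari, Liu and Raz proved that $\Omega(n^2/\varepsilon)$ bits are necessary unless the number of packets is exponential, and conjectured that the right order is $n^2/\varepsilon^2$. We prove this conjecture. The analysis rests on: i) splitting each noisy link into two hops, the first of which is usually switched off; and ii) tracing the content of the memory backward to a small set of packets. It gives three results: i) the memory threshold for parities is $\Theta(n^2/\varepsilon^2)$; ii) for every $(k,\ell,r)$-extractor matrix, the known bound $\Omega(k\ell/\varepsilon)$ improves to $\Omega(k\ell/\varepsilon^2)$; and iii) for small $\varepsilon$, the same memory is needed merely to tell the stream from pure noise.

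## I. Introduction

A destination in a network-coded system receives noisy parities of the source bits. Its maximum-likelihood (ML) rule compares each candidate message with all received packets, so it keeps every packet together with its encoding vector. For uniformly random vectors and links of bias $\varepsilon$, about $n/\varepsilon^2$ packets are needed, and each occupies $n+1$ bits.

Storing packets is only one of two possible designs. A destination may instead update a compact state as the packets arrive. It can add packets together, discard them, or wait for convenient ones, and it can compensate by listening much longer. The question is whether this second design can save more than a constant factor of memory.

The relevant literature is as follows: i) Steinhardt, Valiant and Wager [2] conjectured that noiseless parities require quadratic memory or exponentially many samples, and Raz [3] proved it; ii) Raz [4], Garg, Raz and Tal [5], and Beame, Oveis Gharan and Yang [6] extended this to large classes of encoding matrices; iii) several passes over the stream are treated in [7], [8], and partly quantum memories in [9]; and iv) Garg, Kothari, Liu and Raz [10] proved that noise raises the requirement to $\Omega(n^2/\varepsilon)$ for parities and to $\Omega(k\ell/\varepsilon)$ for extractor matrices. They conjectured that the order for parities is $n^2/\varepsilon^2$.

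To our knowledge, [10] gives the best previous bound. The missing factor has a clear origin. A packet can change a likelihood by a factor $1+\varepsilon$, although it carries only about $\varepsilon^2$ of information. A proof that charges each useful packet its largest possible effect therefore stops at $1/\varepsilon$. To go further, one must identify the useful packets and show that their effects mostly cancel.

Noisy parities also appear in the analysis of Di Renzo, Iezzi and Graziosi [1], which does not consider memory constraints. They observe that a parity of noisy bits behaves like a multi-hop link, whose bias is the product of the individual biases. They then decode with a reliability-weighted metric over these equivalent links. We write one link as two hops, whose biases likewise multiply. The first hop usually replaces its input by a fair coin, and a parity containing such a packet is useless. Hence, when a stored combination is traced back to its constituents, the search soon ends. The likelihood of the packets found in this way is the weighted metric of [1], whose fluctuations can be controlled.

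The contributions are: i) a backward procedure that accounts for an arbitrary $m$-bit state by $O(m/k+\ell)$ packets; ii) the lower bound $\Omega(k\ell/\varepsilon^2)$ for decoding and for detection (Proposition 5); and iii) the conjectured tight bound for parities (Corollary 1).

Several tools come from earlier work. Stopping the process when a likelihood becomes large is due to Raz [4], [5]. Exposing coordinates of unusually high conditional probability is familiar from [13], [14]. Bounding information flow by percolation appears in [11], [12]. Lemma 1 is an analogue of Chang's lemma [15] for random rows. Its proof combines entropy maximization, as in [16], with sample compression [17].

Section II states the model. Section III describes the ML receiver and a genie-aided one. Section IV analyzes the latter, Section V derives the memory threshold, and Section VI concludes.

## II. System Model

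### A. Packets and Destination

Let $M:\mathcal A\times\mathcal X\to\{\pm1\}$ be a finite encoding matrix. The message $x$ has the uniform distribution $\mu$ on $\mathcal X$. Given $x$, the packets $(a_t,b_t)$, $t=1,\dots,T$, are independent, with $a_t$ uniform on $\mathcal A$ and

$$\Pr\{b_t=b\mid a_t,x\}=\frac{1+\varepsilon\, b\,M(a_t,x)}{2}. \tag{1}$$

For parities, $\mathcal A=\mathcal X=\mathbb F_2^n$ and $M(a,x)=(-1)^{\langle a,x\rangle}$. In the *null stream*, each $b_t$ is an independent fair sign.

The destination has a state $v_t$ in a set $V$ with $|V|\le 2^m$. The state $v_0$ is fixed, and $v_t$ is an arbitrary function of $t$, $v_{t-1}$ and the $t$-th packet. The output is a function of $v_T$. Computation is unrestricted. Randomized destinations are covered by conditioning on their coins.

### B. Encoding Matrices

Let $\mathcal D$ be the set of distributions $\nu$ on $\mathcal X$ with $\nu\le 2^\ell\mu$. We call $M$ a *$(k,\ell,r)$-extractor* if, for every $\nu\in\mathcal D$, at most a fraction $2^{-k}$ of the rows satisfy $|\mathbb E_\nu M(a,\cdot)|>2^{-r}$. For $k,r>0$ this forces $|\mathcal X|>2^\ell$, since $\mathcal D$ cannot contain a point mass. Two cases matter here.

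i) The parity matrix is an $(n/4,n/4,n/4)$-extractor. Indeed, Parseval's identity gives $\sum_a(\mathbb E_\nu M(a,\cdot))^2\le2^\ell$, so at most $2^{\ell+2r}$ rows exceed $2^{-r}$.

ii) The hypothesis of [5], [10] is that every submatrix with at least a fraction $2^{-k}$ of the rows and $2^{-\ell}$ of the columns has bias at most $2^{-r}$. Such a matrix is a $(k-1,\ell-1,r)$-extractor. To see this, write $\nu\le2^{\ell-1}\mu$ as a mixture of uniform distributions on sets of $\lceil2^{-\ell}|\mathcal X|\rceil$ columns, and treat the two signs separately.

For the lower bound we assume that $M$ is a $(k,\ell,r)$-extractor and that

$$500\le r\le\min\{k,\ell\},\qquad 0<\varepsilon\le\frac1{4000},\qquad 1\le T\le2^{r/50},\qquad m\le10^{-9}\,\frac{k\ell}{\varepsilon^2}. \tag{2}$$

If $\ell>2^{r/50}$, we replace $\ell$ by $2^{r/50}$, which is at least $r$. This preserves the extractor property, and in this case the bound on $m$ will not be used. Define

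$$K=2^{\lfloor k/4\rfloor},\qquad \theta=\frac1{40},\qquad \beta=\frac\varepsilon\theta,\qquad d=\frac{\ell}{(4000\varepsilon)^2},\qquad \Lambda=2^{\ell/4},$$

$$\Delta(z)=3\cdot2^{-r}z+10\sqrt{\ell z},\qquad \eta=\frac{\Delta(2\sqrt K)}{2\sqrt K}.$$

Then $K\ge16$, $T\le K^{1/4}$, $KT\le2^{k/3}$, $d\ge\ell$, and

$$d\ge\min\Big\{T,\frac{4m}{\log_2K}\Big\},\qquad \beta\,\Delta(\min\{d,T\})\le\ln\Lambda,\qquad \eta T\le\tfrac18\,2^{-r/50}. \tag{3}$$

For the first inequality, $d\ge\ell\ge T$ if $\ell$ was replaced, and otherwise we use (2) and $\log_2K\ge k/5$. In the second, the left side is at most $0.03+\ell/10$. The third follows from $\ell\le2^{r/50}$, which gives $\eta\le9\cdot2^{-0.0525r}$.

## III. Receiver Design

We first record what the ML receiver achieves.

**Proposition 1.** *For parities and any $\varepsilon\in(0,1]$, a destination that stores $T=\lceil4n/\varepsilon^2\rceil$ packets, in $(n+1)T$ bits, decodes with error probability at most $(2/e)^n$.*

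*Proof:* Two distinct messages disagree on a random parity with probability $1/2$. By the Bhattacharyya bound, their pairwise error probability is at most $\big((1+\sqrt{1-\varepsilon^2})/2\big)^T\le e^{-T\varepsilon^2/4}$. Sum over the competing messages. □

The rest of this section builds a genie-aided receiver that is used to analyze an arbitrary destination.

### A. Short Labels and the Equivalent Two-Hop Link

Draw independent uniform rows $a_{t,u}$ for $t\le T$ and $u\le K$. Generate the $t$-th encoding vector as $a_{t,u_t}$, where $u_t$ is uniform on $\{1,\dots,K\}$. This leaves the law of the stream unchanged.

Write $M_{t,u}=M(a_{t,u},\cdot)$. By Lemma 1 in the Appendix, except with probability $6\cdot2^{-k/3}$ the rows have the following property. For all $z>0$ and all coefficients with $|c_{t,u}|\le1$ and $\sum|c_{t,u}|\le z$,

$$\mu\Big\{x:\sum_{t,u}c_{t,u}M_{t,u}(x)>\Delta(z)\Big\}<2^{-\ell}. \tag{4}$$

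Until Section V we fix rows that satisfy (4).

A packet is now a letter $y=(u,b)$ from an alphabet of size $2K$, and the state evolves as $v_t=\Gamma_t(v_{t-1},y_t)$. Put $\sigma_t(y,x)=bM_{t,u}(x)$. Given $x$, the letter $y$ has probability $(1+\varepsilon\sigma_t(y,x))/(2K)$ at time $t$. We write $\operatorname{avg}_y$ for the uniform average over letters.

Biases multiply along a cascade [1, Prop. 1]. The link is therefore equivalent to a hop of bias $\theta$ followed by a hop of bias $\beta$:

$$1+\varepsilon\sigma=(1-\theta)+\theta\,(1+\beta\sigma). \tag{5}$$

The first hop is on with probability $\theta$, and otherwise it outputs a fair coin.

Let $P_0$ be the law under which the message is uniform, the letters are uniform, and the on-off flags $e_t$ are Bernoulli$(\theta)$, all independently. Put $p_t(v)=P_0\{v_t=v\}$.

### B. Backward Disclosure of Packets

Fix a horizon $\tau\le T$. The genie announces $v_\tau$ and then moves backward in time. It discloses a packet if its first hop is on and the packet is unusually favorable to what has been announced so far.

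Formally, a *record* at time $\tau$ is a state $s$. A record at time $t-1$ is a pair $(\omega,o)$, where $\omega$ is a record at time $t$ and $o$ is either a letter or the blank $*$. We denote by $s(\omega)$ the state in $\omega$, and by $|\omega|$ the number of letters in it.

Each record has a weight function on $V$, starting from $W^s(v)=\mathbf 1\{v=s\}$. For a record $\omega$ at time $t\ge1$, let

$$\overline W^\omega(v)=\operatorname{avg}_yW^\omega(\Gamma_t(v,y)),\qquad R^\omega(v,y)=\mathbf 1\big\{W^\omega(\Gamma_t(v,y))>\sqrt K\,\overline W^\omega(v)\big\}.$$

A letter with $R^\omega(v,y)=1$ is called *critical*. By Markov's inequality,

$$\operatorname{avg}_yR^\omega(v,y)\le K^{-1/2}. \tag{6}$$

The weights at time $t-1$ are

$$W^{(\omega,y)}(v)=\frac{\theta}{2K}\,R^\omega(v,y)\,W^\omega(\Gamma_t(v,y)),\qquad W^{(\omega,*)}(v)=\overline W^\omega(v)-\sum_yW^{(\omega,y)}(v). \tag{7}$$

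The random records are defined as follows. Set $\Omega_\tau=v_\tau$. Set $\Omega_{t-1}=(\Omega_t,y_t)$ if $e_t=1$ and $R^{\Omega_t}(v_{t-1},y_t)=1$, and $\Omega_{t-1}=(\Omega_t,*)$ otherwise.

The record $\Omega_t$ depends only on $v_t$ and on the letters and flags after time $t$. Backward induction then shows that $W^\omega(v)$ is the $P_0$-probability of $\Omega_t=\omega$ when the destination is started in state $v$ at time $t$. In particular, for records at time $t$,

$$\sum_\omega W^\omega(v)=1,\qquad\sum_vp_t(v)W^\omega(v)=P_0\{\Omega_t=\omega\}. \tag{8}$$

Finally, the *metric* of a record is

$$\Pi_\omega(x)=\prod_j\big(1+\beta\sigma_j(y_j,x)\big),$$

where the product runs over the letters $y_j$ in $\omega$, each with its time $j$. Up to a constant, $-\ln\Pi_\omega(x)$ is the weighted disagreement count of [1], with weight $\ln\frac{1+\beta}{1-\beta}$, restricted to the disclosed packets. The weights $W^\omega$ do not depend on $x$, which is essential below.

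## IV. Performance Analysis

We proceed in three steps: i) the number of disclosed packets is bounded; ii) the likelihood of a state is compared with the metric; and iii) the comparison is used to show that likelihoods stay small.

### A. Number of Disclosed Packets

**Proposition 2.** *For every horizon $\tau$, $P_0\{|\Omega_0|>d\}\le4\cdot2^{-\ell}$.*

*Proof:* If $d\ge T$, there is nothing to prove. By (3), we may thus assume $d\ge4m/\log_2K$. Let $J=\sum_{t=1}^\tau R^{\Omega_t}(v_{t-1},y_t)$ be the number of critical packets, and fix an integer $i>d$.

First, consider a fixed record $\omega$ at time $0$ with $|\omega|=i$. Let $\omega_t$ be its part at time $t$, and put $J^\omega=\sum_tR^{\omega_t}(v_{t-1},y_t)$. By (6), each summand equals one with conditional probability at most $K^{-1/2}$ given the earlier letters. Hence

$$P_0\{J^\omega\ge8i\}\le(TK^{-1/2})^{8i}\le K^{-2i}.$$

There are at most $2^m(2KT)^i\le2^mK^{3i/2}$ such records, and $J=J^\omega$ whenever $\Omega_0=\omega$. Therefore

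$$P_0\{|\Omega_0|=i,\ J\ge8i\}\le2^mK^{-i/2}\le K^{-i/4}\le2^{-i}. \tag{9}$$

Second, condition on all the letters and expose the flags in the order $e_\tau,\dots,e_1$. Whether packet $t$ is critical is determined before $e_t$ is exposed. A critical packet is then disclosed with probability $\theta$. Consequently,

$$\mathbb E_0\big[4^{|\Omega_0|}(1+3\theta)^{-J}\big]=1.$$

Since $(1+3\theta)^8<2$, the random variable in brackets is at least $2^i$ on the event $\{|\Omega_0|=i,\ J<8i\}$. This event therefore has probability at most $2^{-i}$.

Adding this to (9) and summing over $i>d\ge\ell$ gives the claim. □

The need for the first hop can be seen when the state is the sum of all packets. The last packet is then critical. Disclosing it makes the previous packet critical, and so on through the whole stream. With (5), this chain ends at the first packet whose hop is off. Proposition 2 shows that the same mechanism works for every destination.

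### B. Likelihood of the State

Following [4], we stop the process when the true message becomes too likely. Let $\pi_0(v|x)=\mathbf 1\{v=v_0\}$, and define

$$\bar\pi_t(v|x)=\pi_t(v|x)\,\mathbf 1\{\pi_t(v|x)\le4\Lambda p_t(v)\},$$

$$\pi_t(v'|x)=\sum_v\bar\pi_{t-1}(v|x)\operatorname{avg}_y\big[(1+\varepsilon\sigma_t(y,x))\,\mathbf 1\{\Gamma_t(v,y)=v'\}\big]. \tag{10}$$

The process is *stopped* at the first time $t$ with $\pi_t(v_t|x)>4\Lambda p_t(v_t)$. Thus $\pi_t(v|x)$ is the probability, given $x$, of reaching $v$ at time $t$ without having been stopped earlier. By construction,

$$\bar\pi_t(v|x)\le4\Lambda p_t(v). \tag{11}$$

**Proposition 3.** *For every $\tau\le T$ and every $\mathcal B\subseteq V\times\mathcal X$,*

$$\mathbb E_x\sum_v\pi_\tau(v|x)\mathbf 1_{\mathcal B}(v,x)\le2\Lambda\,P_0\{(v_\tau,x)\in\mathcal B\}+88\,T\,2^{-\ell/2}. \tag{12}$$

*Proof:* For $0\le t\le\tau$, with $\omega$ ranging over the records at time $t$, define

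$$S_t=\mathbb E_x\sum_{\omega,v}\pi_t(v|x)\,W^\omega(v)\,\Pi_\omega(x)\,\mathbf 1\{\Pi_\omega(x)\le\Lambda\}\,\mathbf 1_{\mathcal B}(s(\omega),x).$$

Then $S_\tau$ is the left side of (12). By (8), $S_0\le\Lambda P_0\{(v_\tau,x)\in\mathcal B\}$. It remains to compare $S_t$ with $S_{t-1}$.

*Step 1: Large metrics are rare.* Let $|\omega|\le d$. We have $\ln\Pi_\omega(x)\le\beta\sum_j\sigma_j(y_j,x)$, and the sum has at most $\min\{d,T\}$ terms, each on a different pair $(t,u)$. By (4) and (3), $\mu\{\Pi_\omega>\Lambda\}<2^{-\ell}$. Since $|\Omega_t|\le|\Omega_0|$, and $x$ is independent of $\Omega_t$ under $P_0$, Proposition 2 gives

$$P_0\{\Pi_{\Omega_t}(x)>\Lambda\}\le5\cdot2^{-\ell}\qquad\text{for all }t. \tag{13}$$

*Step 2: Effect of one packet.* Fix a record $\omega$ at time $t\ge1$ and a state $v$. Abbreviate $W(y)=W^\omega(\Gamma_t(v,y))$, $\overline W=\overline W^\omega(v)$, $R(y)=R^\omega(v,y)$ and $\sigma=\sigma_t(y,x)$. Then

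$$\operatorname{avg}_y[W(1+\varepsilon\sigma)]=Y(x)+\varepsilon Z(x),$$

where

$$Y(x)=\operatorname{avg}_y[W(1+\varepsilon\sigma R)],\qquad Z(x)=\operatorname{avg}_y[W\sigma(1-R)].$$

The term $Y$ is accounted for exactly by the disclosure rule. From (7) and $\theta\beta=\varepsilon$,

$$\Pi_\omega(x)\,Y(x)=\sum_oW^{(\omega,o)}(v)\,\Pi_{(\omega,o)}(x). \tag{14}$$

The term $Z$ is small for most messages. If $\overline W=0$, it vanishes. Otherwise, set

$$c_u=\frac{1}{\sqrt K\,\overline W}\sum_{b=\pm1}b\,W(u,b)\,(1-R(u,b)).$$

Non-critical letters satisfy $0\le W\le\sqrt K\,\overline W$, so $|c_u|\le1$. Moreover,

$$\sum_u|c_u|\le2\sqrt K,\qquad Z(x)=\frac{\overline W}{2\sqrt K}\sum_uc_uM_{t,u}(x).$$

By (4), $Z\le\eta\overline W$ outside a set $\mathcal E_{\omega,v}$ with $\mu(\mathcal E_{\omega,v})<2^{-\ell}$. For every $x$ we also have $Z\le\overline W$ and $Y\ge(1-\varepsilon)\overline W\ge\varepsilon\overline W$. Hence

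$$\operatorname{avg}_y[W(1+\varepsilon\sigma)]\le(1+\eta)\,Y(x)+\overline W\,\mathbf 1\{x\in\mathcal E_{\omega,v}\}. \tag{15}$$

*Step 3: Recursion.* Substitute (10) in $S_t$, and apply (15) and (14). Three groups of nonnegative terms result.

i) The terms with $\Pi_{(\omega,o)}(x)\le\Lambda$ contribute at most $(1+\eta)S_{t-1}$, because $\bar\pi_{t-1}\le\pi_{t-1}$.

ii) In the terms with $\Pi_{(\omega,o)}(x)>\Lambda$, we still have $\Pi_{(\omega,o)}(x)\le2\Pi_\omega(x)\le2\Lambda$. By (11), (8) and (13), they contribute at most $(1+\eta)\cdot2\Lambda\cdot4\Lambda\cdot5\cdot2^{-\ell}$.

iii) By (11) and $\sum_\omega\overline W^\omega(v)=1$, the sets $\mathcal E_{\omega,v}$ contribute at most $\Lambda\cdot4\Lambda\cdot2^{-\ell}$.

Since $\Lambda^2=2^{\ell/2}$, we obtain

$$S_t\le(1+\eta)\big(S_{t-1}+44\cdot2^{-\ell/2}\big).$$

By (3), $(1+\eta)^T\le2$. Iterating from $t=\tau$ down to $t=1$ proves (12). □

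### C. Probability of Stopping

**Proposition 4.** *The process is stopped at any given time $\tau\le T$ with probability at most $176\,T\,2^{-\ell/2}$.*

*Proof:* Let $\mathcal B=\{(v,x):\pi_\tau(v|x)>4\Lambda p_\tau(v)\}$. The probability $\Phi$ in question is the left side of (12) for this set. The definition of $\mathcal B$ gives $P_0\{(v_\tau,x)\in\mathcal B\}\le\Phi/(4\Lambda)$. Hence $\Phi\le\Phi/2+88\,T\,2^{-\ell/2}$. □

This bound does not involve the stopping probabilities at earlier times. The errors therefore add over time and do not compound.

## V. Analysis of the Memory Threshold

We can now state the main result.

**Proposition 5.** *Let $M$ be a $(k,\ell,r)$-extractor, and let (2) hold. Then, for every destination with $m$ bits of memory that reads $T$ packets:*

*i) the probability of recovering $x$ is at most $2^{-r/4}$;*

*ii) the probabilities of any event $\{v_T\in V'\}$ under the stream (1) and under the null stream differ by at most $2^{-r/50}$.*

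*Proof:* We first work with fixed rows satisfying (4). The remaining choices of rows add at most $6\cdot2^{-k/3}$ to each bound.

i) Apply Proposition 3 with $\tau=T$ and $\mathcal B=\{(v,x):\text{the output at }v\text{ is }x\}$. Under $P_0$, this set has probability at most $1/|\mathcal X|<2^{-\ell}$. Add the probability of stopping before time $T$, given by Proposition 4. The overall success probability is at most

$$2\cdot2^{-3\ell/4}+176\,T^2\,2^{-\ell/2}+6\cdot2^{-k/3}\le2^{-r/4}.$$

ii) Let $f_t(v)$ be the null probability of ending in $V'$ from state $v$ at time $t$, and put $F_t=\mathbb E_x\sum_v\pi_t(v|x)f_t(v)$. Then $F_0=P_0\{v_T\in V'\}$. By (10),

$$F_t=\mathbb E_x\sum_v\bar\pi_{t-1}(v|x)\Big[f_{t-1}(v)+\frac{\varepsilon}{2K}\sum_uc_u(v)M_{t,u}(x)\Big],$$

where $c_u(v)=\sum_bb\,f_t(\Gamma_t(v,(u,b)))\in[-1,1]$.

Apply (4) with $z=2K$, and note that $\Delta(2K)/(2K)\le\eta$. For each $v$, the second term in brackets is at most $\eta$ outside a set of measure $2^{-\ell}$, and it is at most $1$ everywhere. By (11),

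$$F_t\le F_{t-1}+\eta+4\Lambda2^{-\ell}.$$

The true probability of $\{v_T\in V'\}$ thus exceeds the null probability by at most

$$T\eta+4T\,2^{-3\ell/4}+176\,T^2\,2^{-\ell/2}+6\cdot2^{-k/3}\le2^{-r/50}.$$

The same argument applied to the complement of $V'$ gives the other direction. □

**Corollary 1.** *There is an absolute constant $c>0$ such that the following holds for all large $n$ and all $\varepsilon\in(0,1]$. A destination that reads at most $2^{cn}$ noisy parities and has at most $c\,n^2/\varepsilon^2$ bits of memory recovers $x$ with probability at most $2^{-cn}$.*

*Proof:* For $\varepsilon\le1/4000$, apply Proposition 5 with $k=\ell=r=n/4$.

For larger $\varepsilon$, the claim follows from Raz's theorem [3]. It states that, for some $\alpha>0$, a destination with $n^2/25$ bits of memory and $2^{\alpha n}$ noiseless parities succeeds with probability $O(2^{-\alpha n})$. A destination that receives noiseless parities can add the noise itself, so this bound also applies to noisy ones. □

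Corollary 1 is the conjecture of [10], and Proposition 1 shows that its memory bound is tight up to a constant.

### A. Insights from the Analysis

- *Origin of the exponent.* An $m$-bit state is accounted for by $d=O(m/k+\ell)$ packets. By (4), no choice of $d$ packets raises the log-likelihood by more than $O(1+\varepsilon\sqrt{\ell d})$ on a non-negligible set of messages. This becomes comparable to $\ell$ only when $d$ is of order $\ell/\varepsilon^2$. The worst-case estimate $\varepsilon d$ would give only the order obtained in [10].

- *Role of the short labels.* Disclosing a packet costs $O(k)$ bits in the union bound of Proposition 2, however large $\mathcal A$ is. This is why the general bound does not depend on $|\mathcal A|$.

- *Scope.* The result concerns one pass over the stream and a classical memory. The constants have not been optimized.

### B. Impact of Channel Knowledge

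In [1], knowledge of the link reliabilities changes the diversity order. It also changes the memory threshold.

**Corollary 2.** *Let the biases of the parity packets be drawn independently from a fixed distribution with finite support in $[0,1]$, mean $\bar\varepsilon>0$ and largest value $\varepsilon_*$. With at most $2^{cn}$ packets, the memory needed for reliable decoding is $\Theta(n^2/\bar\varepsilon^{\,2})$ if the destination does not observe the biases, and $\Theta(n^2/\varepsilon_*^2)$ if it does. The implied constants are absolute for $n$ large enough.*

*Proof:* Without the biases, the stream is (1) with $\varepsilon=\bar\varepsilon$, so Proposition 1 and Corollary 1 apply directly.

With the biases, the destination can store only packets of bias $\varepsilon_*$. Enough of them arrive among the first $O(n)$ packets with probability tending to one, and Proposition 1 applies. Conversely, a destination receiving a stream of bias $\varepsilon_*$ can draw each bias itself and degrade the packet accordingly. Corollary 1 therefore applies with $\varepsilon=\varepsilon_*$. □

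## VI. Conclusion

We have shown that decoding noisy parities from fewer than exponentially many packets requires $\Omega(n^2/\varepsilon^2)$ bits of memory, as conjectured in [10]. No processing of the stream saves more than a constant factor over storing the packets. The bound extends to all extractor matrices in the form $\Omega(k\ell/\varepsilon^2)$. The proof turns a two-hop splitting of each link into a procedure that recovers, from an arbitrary memory state, the few packets on which its likelihood depends. Whether the same bound holds for several passes over the stream is left open.

## Appendix: Proof of Lemma 1

**Lemma 1.** *Let $M$ be a $(k,\ell,r)$-extractor with $\ell\ge1$ and $k\ge9$. Let $M_1,\dots,M_N$ be independent uniform rows, with $N\le2^{k/3}$. Except with probability $6\cdot2^{-k/3}$, the following holds for all $z>0$ and all $c\in[-1,1]^N$ with $\sum_i|c_i|\le z$:*

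$$\mu\Big\{x:\sum_ic_iM_i(x)>\Delta(z)\Big\}<2^{-\ell}.$$

*Proof:* For each integer $j\ge1$, put $\rho_j=3\cdot2^{-r}+\sqrt{8\ell/j}$. Let $I$ be a set of at most $j$ signed indices $(i,b)$. Denote by $G_{j,I}$ the minimizer of the relative entropy $D(G\|\mu)$, in nats, over the closed convex set

$$\{G\in\mathcal D:\ b\,\mathbb E_GM_i\ge\rho_j\text{ for all }(i,b)\in I\},$$

whenever this set is nonempty. It depends only on the rows indexed in $I$.

Call $(j,I)$ *bad* if $G_{j,I}$ exists and at least $j$ rows not indexed in $I$ satisfy $|\mathbb E_{G_{j,I}}M_i|>2^{-r}$. By independence and the extractor property, this has probability at most $(N2^{-k})^j$. There are at most $(3N)^j$ sets $I$ for each $j$. Hence some pair is bad with probability at most

$$\sum_{j\ge1}(3N^22^{-k})^j\le6\cdot2^{-k/3}.$$

Assume from now on that no pair is bad.

Fix $\nu\in\mathcal D$ and $j\ge1$. Let $L=\{i:|\mathbb E_\nu M_i|\ge\rho_j\}$, and let $b_i$ be the sign of $\mathbb E_\nu M_i$. Start from $I=\emptyset$. As long as some $i\in L$ has $b_i\mathbb E_{G_{j,I}}M_i<\rho_j/2$, add $(i,b_i)$ to $I$. The distribution $\nu$ satisfies all these constraints, so the minimizer always exists.

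Let $G$ and $G'$ be the minimizers before and after one addition. Then $G'$ is feasible for the problem solved by $G$. The Pythagorean inequality for information projections [18] and Pinsker's inequality give

$$D(G'\|\mu)-D(G\|\mu)\ge D(G'\|G)\ge\tfrac12(\rho_j/2)^2\ge\ell/j.$$

Every $G\in\mathcal D$ has $0\le D(G\|\mu)\le\ell\ln2$. The procedure therefore ends after fewer than $j$ additions.

At that point, every $i\in L$ satisfies $|\mathbb E_{G_{j,I}}M_i|\ge\rho_j/2>2^{-r}$. Since $(j,I)$ is not bad, $|L|<2j$.

Taking $j=\lfloor h/2\rfloor\ge h/3$ for $h\ge2$, the $h$-th largest of the numbers $|\mathbb E_\nu M_i|$ is at most $3\cdot2^{-r}+\sqrt{24\ell/h}$. The same bound is trivial for $h=1$. Since $|c_i|\le1$ and $\sum_i|c_i|\le z$,

$$\mathbb E_\nu\sum_ic_iM_i\le3\cdot2^{-r}z+\int_0^z\sqrt{24\ell/h}\;dh\le\Delta(z). \tag{16}$$

If the set in the statement had measure at least $2^{-\ell}$, the uniform distribution on it would belong to $\mathcal D$ and would violate (16). □
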